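\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newenvironment{defin}{\medskip\noindent{\sc Definition}. }{\par\medskip}
\newenvironment{nota}{\medskip\noindent{\sc Notations}. }{\par\medskip}
\newenvironment{remk}{\medskip\noindent{\sc Remark}. }{\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Generic uniform hyperbolicity of the set of all minimizing orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On a closed manifold of any dimension, we consider all the orbits that minimize the action in the abelian covering, or in any Galois covering of subexponential growth. We prove that the following properties are open and dense in the $C^2$ topology:
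\begin{itemize}
\item for a Finsler metric, the minimal geodesics form a uniformly hyperbolic set;
\item for a time-periodic Tonelli Lagrangian, the minimizers whose speed is below a given bound form a uniformly hyperbolic set.
\end{itemize}
Hence, for a $C^2$-generic time-periodic Lagrangian, the Aubry and Ma\~n\'e sets of \emph{every} cohomology class are hyperbolic.
\end{abstract}

\noindent Keywords: minimizing orbits and measures, Aubry sets, Green bundles, hyperbolicity, generic properties.

\tableofcontents

\section{Introduction}

Throughout, $M$ denotes a closed connected manifold and $\bar M$ a Galois covering of $M$ whose deck group has subexponential growth. The main examples are the maximal abelian covering of an arbitrary $M$ and the universal covering of a torus or a nilmanifold. We deal with two variational problems.
\begin{itemize}
\item Let $F$ be a Finsler metric on $M$, of class $C^2$, strongly convex and not necessarily reversible. Then $\Mc(F)$ is the set of directions tangent to the geodesics whose lifts to $\bar M$ minimize the length between any two of their points.
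\item Let $L:\T\times TM\to\R$ be a time-periodic Tonelli Lagrangian, that is, a $C^2$ function which is superlinear and has positive definite Hessian in the fibers. For $R>0$, $\Mc_R(L)$ is the union of the orbits, defined on $\R$ and of speed at most $R$, whose lifts to $\bar M$ minimize the action with fixed ends on every compact time interval.
\end{itemize}
These sets are compact and invariant. For the abelian covering they carry the whole of Mather's theory \cite{Ma2}: the Mather, Aubry and Ma\~n\'e sets of any cohomology class lie in some $\Mc_R(L)$. (That theory also requires a complete flow. We never use completeness, and our perturbations preserve it because they have compact support.) Our subject is the hyperbolicity of these sets.

\medskip

The first results concern twist maps of the annulus. D.~Goroff \cite{Go} showed that the Aubry--Mather sets of the standard map with a large parameter are all uniformly hyperbolic. P.~Le~Calvez \cite{LC} showed that, for a generic twist map, they are hyperbolic for an open and dense set of rotation numbers.

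In higher dimension, the generic hyperbolicity of the minimizing dynamics is a problem raised by R.~Ma\~n\'e \cite{Mn} and M.~Herman \cite[\S 6.2]{He}. It is now well understood in the $C^2$ topology when \emph{one} cohomology class is fixed in advance. G.~Contreras, A.~Figalli and L.~Rifford \cite{CFR} solved it on surfaces (see also \cite{Co}). Very recently, J.~Du, X.~Su and Ph.~Thieullen \cite{DST} proved in every dimension that the Aubry set of a given class is a hyperbolic periodic orbit or equilibrium for a $C^2$-open and dense set of potentials.

Such a theorem can be applied to countably many classes at a time. Like Le~Calvez's theorem, it leaves an exceptional set of classes, and this set contains all the classes with aperiodic minimizing measures. So one is led to ask: for a generic system, are \emph{all} the minimizing measures hyperbolic? Is the set of all minimizing orbits uniformly hyperbolic?

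\medskip

In high regularity the answer is negative, since K.A.M. tori are persistent, minimizing, and have zero Lyapunov exponents. We prove that it is positive in the $C^2$ topology. Hyperbolicity is read in the cotangent bundle, where the flow is $C^1$, and Lagrangians carry the Whitney topology.

\begin{thm}\label{main}
Let $M$ be a closed manifold of any dimension.
\begin{enumerate}
\item The Finsler metrics $F$ such that $\Mc(F)$ is uniformly hyperbolic form a $C^2$-open and dense set.
\item For every $R>0$, the time-periodic Tonelli Lagrangians $L$ such that $\Mc_R(L)$ is uniformly hyperbolic form a $C^2$-open and dense set.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
For a $C^2$-generic time-periodic Tonelli Lagrangian, all the sets $\Mc_R(L)$ are uniformly hyperbolic and their union has Hausdorff dimension at most $1$. In particular, the Ma\~n\'e set of every cohomology class is hyperbolic, and no minimizing measure has a zero Lyapunov exponent transverse to the flow. For a $C^2$-generic Finsler metric, $\Mc(F)$ has Hausdorff dimension at most $1$.
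\end{cor}

Let us compare this with earlier work.
\begin{itemize}
\item Two generic results already concerned all classes at once. P.~Bernard and G.~Contreras \cite{BC} bound the number of ergodic minimizing measures in each class. M.-C.~Arnaud \cite{Ar2} shows, in the autonomous case, that the union of the Ma\~n\'e sets has empty interior. Neither result deals with Lyapunov exponents.
\item Our perturbations depend on the velocity, as in \cite{LC}, whereas \cite{BC,CFR,DST} only add potentials. We do not prove Theorem \ref{main} for potentials, nor within the class of Riemannian metrics.
\end{itemize}

The difficulty is that a perturbation which helps one family of minimizers can make another family degenerate. We therefore use perturbations that are convex \emph{along the new minimizers}. They consist of very small wells, placed only in the directions where the finite-time Green bundles are close to each other. In those directions a minimizer has to sit near the bottom of a well. These directions have to be chosen in a locally constant way, so we first cut the set of minimizers into small pieces.

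Section \ref{s2} gives a finite-time criterion for hyperbolicity. In Section \ref{s3} we state the cutting result and deduce Theorem \ref{main} from it. The cutting result and Corollary \ref{cor} are proved in Section \ref{s4}, which is the only place where the growth of $\bar M$ matters.

\section{Index forms, Green bundles and hyperbolicity}\label{s2}

\subsection{A common setting}

In the Finsler case we put $N=M$ and $\bar N=\bar M$, and $\Sigma=\Sigma_0$ is the bundle of oriented tangent directions. In the Lagrangian case we put $N=\T\times M$ and $\bar N=\R\times\bar M$. Then $\Sigma$ is the set of directions $(1,v)$ and $\Sigma_0=\{|v|\le R\}$. After adding a constant to $L$, the action is the length for the positive homogeneous function $F(t,q;\lambda,v)=\lambda L(t,q,v/\lambda)$, $\lambda>0$.

In both cases we call $F$ a \emph{metric}. We write $\ell_F$ for its length, $\varphi_t=\varphi^F_t$ for its geodesic flow on $\Sigma$ parametrized by $F$-length, and $\Mc(F)\subset\Sigma_0$ for the set of Theorem \ref{main}. A \emph{minimal geodesic} is a lift to $\bar N$ of a geodesic of $\Mc(F)$. We let $n=\dim N$ and assume $n\ge2$, the other case being trivial.

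\begin{nota}
We fix Riemannian distances, all denoted by $d$, and a compact neighborhood $\Sigma_1$ of $\Sigma_0$ in $\Sigma$. Perturbations are supported in $\Sigma_1$, norms are taken there, and ``smooth'' means $C^\infty$ on $\Sigma_1$. Convergence of metrics is uniform on compact subsets of $\Sigma$.

We work in a small $C^2$-neighborhood $\Nc$ of a given metric $F_0$. Unless otherwise stated, the positive constants $C,c,\Lambda$ are \emph{uniform}, that is, valid for all metrics of $\Nc$. The values of $C$ and $c$ may change from line to line.
\end{nota}

We use three elementary facts.
\begin{itemize}
\item[(F1)] For $F,F'\in\Nc$ and orbit segments in $\Sigma_1$,
$$d(\varphi^F_tz,\varphi^{F'}_tz')\le Ce^{\Lambda|t|}\big(d(z,z')+\|F-F'\|_{C^1}\big).$$
Indeed, the position and momentum of an $F'$-geodesic satisfy Hamilton's equations for $F^2/2$ up to an error $O(\|F-F'\|_{C^1})$, and Gronwall's lemma applies.
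\item[(F2)] If $F_j\in\Nc$ tends to $F\in\Nc$ in $C^1$ and $z_j\in\Mc(F_j)$ tends to $z$, then $z\in\Mc(F)$. Indeed, the orbits converge by (F1), and minimality passes to the limit.
\item[(F3)] Let $\gamma,\gamma'$ be segments, of length at least $1/2$, of minimal geodesics of $F,F'\in\Nc$ respectively. If their corresponding ends are at distance at most $\sigma$, with $\sigma$ small, then $\ell_F(\gamma)\le\ell_F(\gamma')+C\sigma$. To see this, deform $\gamma'$ near its ends into a competitor of $\gamma$.
\end{itemize}

In a chart $(x,y)\in\R\times\R^{n-1}$ of $N$, a direction with $dx>0$ has coordinates $(x,y,y')$. The length of a graph is $\int\Lc(x,y,y')\,dx$, where $\Lc(x,y,y')=F(x,y;1,y')$.

\begin{defin}
A \emph{section} is a set $D=\{x=0,\ |y|\le a,\ |y'|\le a\}$, in such a chart, contained in the interior of $\Sigma_1$. Its \emph{core} $D'$ is obtained by replacing $a$ with $a/2$.
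\end{defin}

By compactness we can fix finitely many sections such that, for $F\in\Nc$, every orbit of $\Mc(F)$ meets a core in every time interval of length $1$. We treat them as disjoint spaces. We also fix a small $\tau>0$ such that the orbits issued from a section reach $\{x=\tau\}$ in time less than $1$, without leaving the chart or the interior of $\Sigma_1$. For $E\subset D$, the \emph{box} $B_F(E)$ is the union of these arcs issued from $E$.

\subsection{Bounded Jacobi fields}

A minimal geodesic $\gamma$ is embedded in $\bar N$. So each of its compact segments is a graph in some chart $(x,y)$ of a tube. If $\gamma$ starts on a section, we take a chart that agrees with the chart of the section for $0\le x\le\tau$. For a field $W(x)\in\R^{n-1}$ we write $\hat W=(W,W')$. The index form is
$$Q(W)=\int D^2\Lc(\hat W,\hat W)\,dx .$$
It is nonnegative on compactly supported fields. Hence $\gamma$ has no conjugate points, and $Q$ is coercive on the space $H^1_0$ of every compact segment. We take $\tau$ so small that $Q(Z)\ge c\|Z\|^2_{H^1}$ for $Z\in H^1_0([0,\tau])$, with $c$ uniform.

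The \emph{reduced cocycle} is the linearized flow modulo the vector field. In the cotangent bundle it is a continuous symplectic cocycle on the contact hyperplanes, and it depends continuously on $F$ in the $C^2$ topology. Its orbits correspond to the Jacobi fields $J$.

For $T\ge2$, let $f_T$ be the function of the flow time that equals $1$ on $[-1,1]$, vanishes outside $[-T,T]$, and is affine in between. An integration by parts gives $Q(fJ)=\int (df/dx)^2\,\Lc_{y'y'}(J,J)\,dx$. Thus, if $J$ comes from an orbit of the reduced cocycle of norm at most $b$,
\begin{equation}\label{cut}
Q(f_TJ)\le Cb^2/T .
\end{equation}

The next lemma follows from the fact that bounded orbits lie in the Green bundles \cite{CI,Ar1}. We include a direct proof.

\begin{lemma}\label{novanish}
Over $\Mc(F)$, the Jacobi field of a nonzero bounded orbit of the reduced cocycle never vanishes.
\end{lemma}

\begin{proof}
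Suppose that $J(0)=0$. Let $W_T$ equal $f_TJ$ for positive times and $0$ for negative times. As in (\ref{cut}), $Q(W_T)\to0$ when $T\to\infty$. For $Z$ supported near $0$ we have $Q(W_T,Z)=-\Lc_{y'y'}(J'(0),Z(0))$. The Cauchy--Schwarz inequality for the nonnegative form $Q$ gives $J'(0)=0$, so $J=0$.
\end{proof}

We shall use the following theorem of Arnaud \cite{Ar3} (see also \cite{CI}): \emph{a continuous symplectic cocycle over a compact metric space which has no nonzero bounded orbit is uniformly hyperbolic.} So $\Mc(F)$ is uniformly hyperbolic if and only if its reduced cocycle has no nonzero bounded orbit.

\begin{lemma}\label{open}
The uniform hyperbolicity of $\Mc(F)$ is a $C^2$-open property.
\end{lemma}

\begin{proof}
Let $F_j\to F$ in $C^2$, with $\Mc(F_j)$ not hyperbolic. Choose unit vectors over $\Mc(F_j)$ whose orbits have norm at most $2$. By (F2), any limit is a unit vector over $\Mc(F)$, and its orbit is bounded.
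\end{proof}

\subsection{A finite-time criterion}

\begin{nota}
Let $z\in\Mc(F)\cap D$, with geodesic $\gamma$. For $u\in\R^{n-1}$ we set
$$\Delta^F_T(z)(u)=\min\{Q(W):\ W\text{ supported in }\gamma([-T,T]),\ W(0)=u\}.$$
\end{nota}

This positive definite quadratic form is the height between the images at $z$ of the verticals at $\varphi_{-T}z$ and $\varphi_Tz$. When $T\to\infty$, it decreases to the height between the two Green bundles. The minimum is attained by a field which is a Jacobi field on each side of $0$.

\begin{lemma}\label{crit}
After shrinking $\Nc$, there is $C_0>0$ with the following property. If $F\in\Nc$ and $\Mc(F)$ is not hyperbolic, then there are a point $z\in\Mc(F)$ in a core and $u\ne0$ such that $T\Delta_T^F(z)(u)\le C_0|u|^2$ for all $T\ge2$.
\end{lemma}

\begin{proof}
Take a nonzero bounded orbit at a time when its norm exceeds half of its supremum, and follow it to the next core. This gives a unit vector over a point $z$ of a core, whose orbit is bounded by a uniform constant. Let $u=J(0)$.

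If $\Nc$ is small enough, $|u|$ has a uniform positive lower bound. Otherwise a limit as $F\to F_0$ would contradict Lemma \ref{novanish} for $F_0$. We conclude with (\ref{cut}).
\end{proof}

\begin{defin}
A point $z\in\Mc(F)\cap D$ is \emph{stiff} if $T\Delta^F_T(z)-C_0|\cdot|^2$ is positive definite for some $T\ge2$. A compact subset $K$ of the sections is \emph{safe} for $F$ if every point of $K\cap\Mc(F)$ is stiff.
\end{defin}

By Lemma \ref{crit}, our task is to make all the cores safe. We need to know which perturbations preserve safety.

Let $F_j=(1+G_j)F\in\Nc$ with $G_j\to0$ in $C^1$, and let $z_j\in\Mc(F_j)$ tend to $z$. In a tube around a compact segment of the geodesic of $z$, the geodesics $\gamma_j$ of $z_j$ are graphs and converge in $C^1$. Their index forms satisfy
\begin{equation}\label{expand}
Q_j(W)=Q(W)+\int\Lc\,D^2G_j(\hat W,\hat W)\,dx+o(1)\|W\|_{H^1}^2,
\end{equation}
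where $D^2G_j$ is evaluated along $\gamma_j$. Note that $D^2G_j$ is independent of the chart up to $o(1)$.

\begin{lemma}\label{persist}
In this situation, assume that $z_j\in D$.
\begin{enumerate}
\item If $G_j\to0$ in $C^2$, then $\Delta_T^{F_j}(z_j)\to\Delta_T^F(z)$.
\item If $D^2G_j\ge-o(1)$ uniformly on $\Mc(F_j)$, then $\Delta_T^{F_j}(z_j)\ge\Delta_T^F(z)-o(1)$.
\end{enumerate}
In both cases, a compact set that is safe for $F$ is safe for $F_j$ when $j$ is large.
\end{lemma}

\begin{proof}
The form $Q$ is coercive on $\gamma([-T-\frac12,T+\frac12])$. So (\ref{expand}) gives $Q_j=(1+o(1))Q$ in the first case and $Q_j\ge(1-o(1))Q$ in the second. The $x$-intervals corresponding to $\gamma_j([-T,T])$ converge, and the constrained minimum of a coercive form depends continuously on the ends of the interval. This proves 1 and 2.

If the last assertion failed, non-stiff points $z_j$ would accumulate at a stiff point $z$, contrary to 1 or 2.
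\end{proof}

\section{Pinning the minimizers}\label{s3}

We postpone the proof of the following result to Section \ref{s4}.

\begin{prop}[cutting]\label{cutting}
Let $D$ be a section and $\rho>0$. Every metric of $\Nc$ is a $C^2$-limit of smooth metrics $F$ such that $\Mc(F)\cap D$ is a finite union of disjoint compact sets of diameter less than $\rho$.
\end{prop}

\subsection{Pinning in one box}

Given $\eps>0$, we set
$$\theta=\eps/1000,\qquad T=\max(2,C_0/\theta).$$

\begin{defin}
Let $U$ be an open subset of a section $D$, with $\bar U$ disjoint from the boundary of $D$. We say that $U$ is \emph{admissible} for $F$ if $\Mc(F)\cap\partial U=\emptyset$ and no orbit of $\Mc(F)$ meets $\bar U$ twice in a time interval of length $T+2$.
\end{defin}

By (F1) and (F2), admissibility persists under $C^1$-small perturbations within $\Nc$.

The next proposition is a small-scale version of the pinning in the anti-integrable limit of Aubry and Abramovici \cite{AA}.

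\begin{prop}\label{pin}
There are uniform constants $C_1,\eps_0>0$ such that the following holds for $\eps<\eps_0$. Let $F$ be smooth, with its $C^2$-ball of radius $2C_1\eps$ contained in $\Nc$. Let $U$ be admissible, let $K$ be safe, and let $\Omega$ be an open neighborhood of $B_F(\bar U)$. Then for every $\delta>0$ there is a smooth metric $F'$ for which $K\cup\bar U$ is safe and
$$\|F'-F\|_{C^1}\le\delta,\qquad |D^2(F'-F)|\le\delta+C_1\eps\,{\bf 1}_\Omega .$$
\end{prop}

\begin{proof}
\emph{The soft directions.} By Lemma \ref{persist}, the map $(F,z)\mapsto\Delta_T^F(z)$ is continuous for $z\in\Mc(F)\cap D$. We apply Proposition \ref{cutting} with $\rho$ small. After an arbitrarily $C^2$-small change of $F$, which preserves the hypotheses, $\Mc(F)\cap\bar U$ is a finite disjoint union of compact sets $E_k\subset U$, and there are positive forms $\Delta_k$ with
$$\|\Delta^F_T(z)-\Delta_k\|\le\theta\qquad(z\in E_k).$$

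For each $k$, choose an orthonormal eigenbasis $(e_i)$ of $\Delta_k$. We call $i$ \emph{soft} if its eigenvalue is at most $3\theta$, and we let $\Pi$ be the orthogonal projection on the span of the soft vectors. For $z\in E_k$,
\begin{equation}\label{soft}
\Delta^F_T(z)(e_i)\le4\theta\quad(i\text{ soft}),\qquad
\Delta^F_T(z)(u)\ge3\theta|u-\Pi u|^2-\theta|u|^2 .
\end{equation}

\emph{The perturbation.} Near the box, let $Y(x,y,y')$ be the position at $x=0$ of the $F$-geodesic through $(x,y,y')$. This smooth function is constant along the orbits, and $|dY|\le C$ by (F1). For a Jacobi field $J$ on $[0,\tau]$ we have $dY(\hat J)=J(0)$.

Choose smooth functions $0\le\psi_k\le1$ with disjoint supports in $U$, such that $\psi_k=1$ near $E_k$. Extend them to the box so that they are constant along orbits. Fix once and for all a smooth $\chi\ge0$, supported in $(0,\tau)$, with $\int\chi=1$. Define $F_r$ by $F_r=F$ outside the box and, in the box,
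$$\Lc_r=\Lc+\eps r^2\chi(x)\sum_k\psi_k\sum_{i\text{ soft}}(1-\cos a_i),\qquad a_i=\frac{e_i\cdot Y}{r}.$$

The derivatives of $\psi_k$ and the second derivatives of $Y$ are not uniformly bounded, but they only enter terms of higher order in $r$. Hence, for $r$ small,
$$\|F_r-F\|_{C^1}\le C\eps r,\qquad\|F_r-F\|_{C^2}\le C_1\eps,$$
with uniform constants. We show that $F'=F_r$ works for $r$ small.

\medskip
\emph{The new minimizers lie near the bottoms of the wells.} Consider any sequence $r\to0$ and points $z_r\in\Mc(F_r)\cap\bar U$. By (F2) we may assume that $z_r\to z\in E_k$. Let $\gamma_r$ and $\gamma$ be the corresponding geodesics.

By admissibility, $\gamma([-T-\frac12,T+\frac12])$ meets the support of the perturbation only for $0<x<\tau$, and $\psi_k=1$ near that arc. The same holds for curves $C^1$-close to $\gamma$. By (F1), $Y$ varies by at most $C\eps r$ along $\gamma_r$ for $0\le x\le\tau$. So, if $\eps_0$ is small, each $a_i$ has oscillation at most $1/10$ there.

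Let $i$ be soft and let $W$ realize $\Delta_T^F(z)(e_i)$. Then $Q(W)\le4\theta$, and $dY(\hat W)=e_i$ along $\gamma$ on $[0,\tau]$. For fixed $s\in\R$, compare the $F_r$-lengths of $\gamma_r+rsW$ and $\gamma_r$. The difference is nonnegative and the first variation vanishes. Subtracting the first variation and dividing by $r^2$, we get
$$0\le\frac{s^2}{2}Q(W)+\eps\int\chi\,\big(\cos a_i-\cos(a_i+s)-s\sin a_i\big)\,dx+o(1),$$
where $a_i$ is evaluated along $\gamma_r$. We take $s=\pm2\pi$, and then we add the two inequalities for $s=\pm\pi$. This gives
$$\Big|\int\chi\sin a_i\,dx\Big|\le\frac{4\pi\theta}{\eps}+o(1),\qquad
\int\chi\cos a_i\,dx\ge-\frac{\pi^2\theta}{\eps}+o(1).$$
With the bound on the oscillation, we obtain $|\sin a_i|\le1/8$ and $\cos a_i\ge-1/8$ on $[0,\tau]$ for $r$ small. Hence
\begin{equation}\label{bottom}
\cos a_i\ge1/2\quad\text{along }\gamma_r\text{ for }0\le x\le\tau .
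\end{equation}

For $r$ small, every point of $\Mc(F_r)$ in the support of the perturbation lies on an arc issued from $\Mc(F_r)\cap\bar U$. Since the sequence was arbitrary, (\ref{bottom}) holds at all these points. There we have
$$D^2(\Lc_r-\Lc)=\eps\chi\sum_{i\text{ soft}}\cos a_i\,(e_i\cdot dY)^2+o(1)\ \ge\ \frac\eps2\,\chi\,|\Pi\,dY|^2-o(1).$$
By part 2 of Lemma \ref{persist}, $K$ is still safe.

\medskip
\emph{The set $\bar U$ is safe.} Take $z_r\to z\in E_k$ as before. By (\ref{expand}), the index form of $\gamma_r$ is at least $(1-o(1))\tilde Q$, where
$$\tilde Q(W)=Q(W)+\frac\eps2\int\chi\,|\Pi\,dY(\hat W)|^2dx .$$

Let $W$ be supported in $\gamma([-T,T])$, with $W(0)=u$. Write $W=W_1+Z$, where $Z\in H^1_0([0,\tau])$ and $W_1$ is a Jacobi field on $[0,\tau]$. Then $Q(W)=Q(W_1)+Q(Z)$ and $dY(\hat W)=u+dY(\hat Z)$ on $[0,\tau]$. Therefore
$$\tilde Q(W)\ge\Delta_T^F(z)(u)+\frac\eps4|\Pi u|^2+(c-C\eps)\|Z\|^2_{H^1}\ge2\theta|u|^2,$$
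by (\ref{soft}), if $\eps_0$ is small. As in Lemma \ref{persist}, we deduce $\Delta_T^{F_r}(z_r)\ge(2\theta-o(1))|\cdot|^2$. Since $\theta T\ge C_0$, the point $z_r$ is stiff for $r$ small. The sequence being arbitrary, $\bar U$ is safe for $r$ small.
\end{proof}

\subsection{Short closed orbits}

An admissible set cannot contain a minimizing periodic point of small period. We treat these points by the device of Contreras and Iturriaga \cite{CI}.

\begin{lemma}\label{closed}
Let $P>0$. Every metric of $\Nc$ is a $C^2$-limit of smooth metrics $F$ such that the points of $\Mc(F)\cap D$ which are periodic with period at most $P$ are all stiff.
\end{lemma}

\begin{proof}
Closed orbits are generically nondegenerate. This is the bumpy metric theorem in the Finsler case \cite[Theorem 3]{RT}, and the conservative Kupka--Smale theorem in the time-periodic case \cite{Ro}. So we may start from a smooth $F$ whose closed orbits in $\Sigma_0$ of period at most $P+1$, iterates included, are nondegenerate. The closed orbits of $\Mc(F)$ of period at most $P$ are then finite in number. Let $O$ be their union.

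Take a smooth $\psi\ge0$ equal to $d(\cdot,O)^2$ near $O$, and put $F_\eta=(1+\eta\psi)F$. The orbits of $O$ remain minimal. Along them, the index form increases by at least a positive multiple of $\eta\|W\|^2_{H^1([0,\tau])}$. So $\Delta_T^{F_\eta}$ has a positive lower bound independent of $T$ on $O\cap D$, and these points are stiff.

By (F2), the closed orbits of $\Mc(F_\eta)$ of period at most $P$ accumulate on $O$ as $\eta\to0$. By nondegeneracy they belong to $O$ for $\eta$ small.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Openness is Lemma \ref{open}. For density we treat the cores one after the other. By Lemma \ref{crit}, it suffices to prove the following: \emph{if $F\in\Nc$, $K$ is safe and $D$ is a section, then $K\cup D'$ is safe for metrics arbitrarily $C^2$-close to $F$.}

Fix a small $\eps$, which determines $T$. After a perturbation given by Lemma \ref{closed}, the periodic points of $\Mc(F)\cap D$ of period at most $T+2$ are stiff. The set $\Zc$ of non-stiff points of $\Mc(F)\cap D'$ is compact by Lemma \ref{persist}, and contains none of these periodic points. We may assume that it is not empty. There is then $\rho>0$ such that:
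\begin{itemize}
\item for $z\in\Zc$, the closed ball of $D$ with center $z$ and radius $3\rho$ avoids the boundary of $D$, and no orbit of $\Mc(F)$ meets it twice in a time interval of length $T+2$;
\item the set $K_1=K\cup\{z\in D':d(z,\Zc)\ge\rho\}$ is safe.
\end{itemize}

With $\Zc$ and $\rho$ kept fixed, both properties persist under $C^2$-small perturbations. By Proposition \ref{cutting}, we may thus assume moreover that $F$ is smooth and that $\Mc(F)\cap D$ is a finite disjoint union of compact pieces of diameter less than $\rho$.

Consider the pieces that meet $D'\setminus K_1$. Each lies within $2\rho$ of a point of $\Zc$. So they have admissible neighborhoods $U_1,\dots,U_m$ with disjoint closures. The set
$$K_2=K\cup\big(D'\setminus(U_1\cup\dots\cup U_m)\big)$$
is safe. The boxes $B_F(\bar U_j)$ are disjoint, so they have disjoint open neighborhoods $\Omega_j$.

We now apply Proposition \ref{pin} for $j=1,\dots,m$ in turn, with $U_j$, $\Omega_j$ and the safe set $K_2\cup\bar U_1\cup\dots\cup\bar U_{j-1}$. At each step we take $\delta\le\eps/m$, so small that the remaining sets $U_i$ stay admissible and their boxes stay in $\Omega_i$. At the end, $K\cup D'$ is safe. Because the $\Omega_j$ are disjoint, the accumulated perturbation has $C^2$ norm at most $C\eps$ at every step, with $C$ independent of $m$. This proves Theorem \ref{main}. \qed

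\section{Proof of the cutting result}\label{s4}

We first show that, for suitable nearby metrics, there are few minimal geodesics. We then show that, after a perturbation, a continuum of minimal geodesics would produce exponentially many of them.

\begin{nota}
For a compact interval $I$ we put $d_I(z,z')=\max_{t\in I}d(\varphi_tz,\varphi_tz')$. We fix a small $s_0>0$ and put
$$d^\perp(z,z')=\min_{|s|\le s_0}d(\varphi_sz,z').$$
Both depend continuously on the metric. A \emph{continuum} is a compact connected set.
\end{nota}

\subsection{Counting minimal geodesics}

The proof below is a quantitative form of the convexity argument of Bernard and Contreras \cite{BC}.

\begin{prop}\label{few}
Let $F\in\Nc$ be smooth and let $r,h>0$. For every large $S$ there is a smooth metric $F_S$, tending to $F$ in $C^2$ as $S\to\infty$, such that every subset of $\Mc(F_S)$ which is $r$-separated for $d_{[0,S]}$ has at most $e^{hS}$ points.
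\end{prop}

\begin{proof}
Put $k=2n+1$ and $A=k(2n+2k+3)+1$. Choose an integer $m$ with $4nA\Lambda/m<h$, and set
$$s=e^{-2\Lambda S/m},\qquad\sigma=s^A .$$

Let $(\zeta_b)$ be a maximal $s$-separated subset of $\Sigma_0$. It has at most $Cs^{-2n}$ points. Choose smooth functions $0\le\psi_b\le1$, equal to $1$ on $B(\zeta_b,2s)$, supported in $B(\zeta_b,3s)$, and of $C^2$ norm at most $Cs^{-2}$. Consider the family
$$F^a=\Big(1+\sum_ba_b\psi_b\Big)F,\qquad a_b\in[0,s^3].$$
The supports have bounded overlap, so $\|F^a-F\|_{C^2}\le Cs$. The length is affine in the parameter:
$$\ell_{F^a}(\gamma)=\ell_F(\gamma)+a\cdot w(\gamma),\qquad w_b(\gamma)=\int_\gamma\psi_bF .$$

By a \emph{segment} of $F^a$ we mean a piece of length $S$ of a minimal geodesic of $F^a$, starting in a fixed compact fundamental domain of $\bar N$. Cover the possible ends by closed balls of radius $\sigma$. A \emph{type} is a pair of such balls, one for each end. By subexponential growth, $e^{o(S)}\sigma^{-2n}$ types suffice.

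\medskip
\emph{Bad parameters.} Fix a type and distinct indices $b_1,\dots,b_k$. We call $a$ \emph{bad} if $F^a$ has segments $\gamma_0,\dots,\gamma_k$ of this type such that
$$w_{b_i}(\gamma_i)\ge cs,\qquad w_{b_i}(\gamma_j)=0\quad(0\le j<i\le k).$$
Here $c$ is chosen so that $w_b\ge cs$ for every segment whose orbit passes within $s$ of $\zeta_b$. The bad set is closed by (F2). To estimate its measure we freeze the other parameters, and regard $a$ and $w$ as elements of $\R^k$.

For $a$ bad, the points $w(\gamma_i)$ span a simplex $\mathcal S_a\subset[0,S]^k$ of volume at least $(cs)^k/k!$. So $\mathcal S_a$ contains a ball of radius $2\kappa$, where $\kappa=c's^k/S^{k-1}$ and $c'$ is uniform. Hence it contains one ball out of a fixed family of $(CS/\kappa)^k$ balls of radius $\kappa$.

If $\gamma$ and $\gamma'$ are segments of the given type for $F^a$ and $F^{a'}$, then adding the two inequalities given by (F3) yields
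$$(a'-a)\cdot\big(w(\gamma')-w(\gamma)\big)\le C\sigma .$$
This inequality extends to the points of $\mathcal S_a$ and $\mathcal S_{a'}$. If both simplices contain the same ball of radius $\kappa$, it gives $|a-a'|\le C\sigma/\kappa$. By Fubini's theorem, the proportion of bad parameters is at most $\big(CS\sigma/(\kappa^2s^3)\big)^k$.

Summing over types and indices, we get a proportion at most
$$e^{o(S)}\sigma^{-2n}\,(Cs^{-2n})^k\Big(\frac{CS\sigma}{\kappa^2s^3}\Big)^k=e^{o(S)}\,\sigma\,s^{-k(2n+2k+3)}=e^{o(S)}s .$$
This tends to $0$. For $S$ large we can therefore choose a parameter $a$ which is never bad, and we set $F_S=F^a$.

\medskip
\emph{Counting.} Fix a type, and view its segments as orbit arcs in $\Sigma_0$. Select $\gamma_0,\gamma_1,\dots$ for as long as possible, so that each $\gamma_i$ with $i\ge1$ has a point at distance more than $4s$ from the previous arcs. Let $\zeta_{b_i}$ be within $s$ of that point. If we reached $\gamma_k$, the parameter would be bad. So all the arcs of this type lie within $4s$ of the union of at most $k$ of them.

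On these $k$ arcs, mark points at time intervals equal to a small multiple of $r$. There are at most $CS/r$ marks. Let $z$ be the initial point of an arc of the given type and let $0\le i<m$. By (F1), and since $se^{\Lambda S/m}\to0$, the point $\varphi_{iS/m}z$ is at $d_{[0,S/m]}$-distance less than $r/2$ from some mark.

Two points with the same type and the same $m$ marks are not $r$-separated. A separated set thus has at most
$$e^{o(S)}\sigma^{-2n}(CS/r)^m=e^{4nA\Lambda S/m+o(S)}\le e^{hS}$$
points.
\end{proof}

\subsection{Removing the continua that stay small}

The perturbation below consists of thin concave walls. As in Mather's argument for the non-existence of invariant circles \cite{Ma1}, certain orbits that run inside a wall have a negative second variation.

\begin{prop}\label{walls}
Let $F\in\Nc$ be smooth and let $c_1>0$. Given a $C^2$-neighborhood of $F$, for every small $r>0$ it contains a smooth metric $F_r$ such that no continuum $\Gamma\subset\Mc(F_r)$ has both of the following properties:
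\begin{enumerate}
\item[(i)] ${\rm diam}\,\varphi_t\Gamma\le4r$ for all $t\in\R$;
\item[(ii)] $d^\perp(z,z')\ge c_1r$ for some $z,z'\in\Gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
In this proof the constants may depend on $F$ and $c_1$, but not on $\eps$, $r$ or $T$. Let $X$ be the vector field of $\varphi^F$.

Choose finitely many flow boxes for $F$ in $\Sigma_1$, with transverse coordinates $Y^1_\alpha,\dots,Y^{2n-2}_\alpha$ that are constant along orbits, and with cut-off functions $0\le\psi_\alpha\le1$. We do this so that, for some $t_0\in(0,1)$ and every $z\in\Sigma_0$, one of the $\psi_\alpha$ equals $1$ near $\varphi^F_{[0,t_0]}z$. There is $p>0$ such that, if $\xi$ is a vector over the support of $\psi_\alpha$ at distance at least $c_1$ from $\R X$, then $|dY^i_\alpha(\xi)|\ge2p$ for some $i$.

Let $0\le\beta\le1$ be smooth and $p$-periodic, equal to $1$ within $r$ of $p\Z$, and to $0$ at distance at least $2r$ from $p\Z$. Let $\bar\beta$ be its mean, and let $\omega$ be the $p$-periodic function with $\omega(0)=0$ and $\omega''=\bar\beta-\beta$. For $r$ small,
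$$|\omega|+|\omega'|\le Cr,\qquad-1\le\omega''\le Cr,\qquad\omega''\le-\tfrac12\ \text{ on }\ p\Z+[-r,r].$$
Set $F_r=(1+G_r)F$, where
$$G_r=\eps r^2\sum_{\alpha,i}\psi_\alpha\,\omega(Y^i_\alpha/r).$$
Then
$$\|G_r\|_{C^1}\le C\eps r^2,\qquad D^2G_r=\eps\sum_{\alpha,i}\psi_\alpha\,\omega''(Y^i_\alpha/r)\,(dY^i_\alpha)^2+o(1).$$

We fix $\eps$ so small that $F_r$ lies in the given neighborhood. By (F1) we can also ensure that, in the $\alpha$-th box, $Y^i_\alpha$ varies by at most $r^2$ along any $F_r$-orbit arc of duration $t_0$.

Suppose that continua $\Gamma_r$ satisfying (i) and (ii) exist for a sequence $r\to0$, with points $z_r,z'_r$ as in (ii). We may assume that $z_r\to z\in\Mc(F)$ and, in a chart, that $(z'_r-z_r)/r\to\xi$. On bounded time intervals, the flows of $F_r$ and $F$ differ by $O(r^2)$. So (i) and (ii) give
$$|D\varphi^F_t\xi|\le4\quad(t\in\R),\qquad d(\xi,\R X)\ge c_1 .$$

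Take $\alpha$ associated with $z$, and $i$ with $|dY_\alpha^i(\xi)|\ge2p$. For $r$ small, the oscillation of $Y^i_\alpha/r$ on $\Gamma_r$ exceeds $p$. By connectedness, there is $z''_r\in\Gamma_r$ with $Y_\alpha^i(z''_r)/r\in p\Z$. We have $z_r''\to z$, and $\omega''(Y^i_\alpha/r)\le-1/2$ along the $F_r$-orbit of $z''_r$ for $0\le t\le t_0$.

Let $J$ be the Jacobi field of $\xi$. We test the index form $Q_r$ of $z_r''$ on $f_TJ$. For $0\le t\le t_0$ we have $f_T=1$ and $dY^i_\alpha(\hat J)=dY^i_\alpha(\xi)$. All the other contributions to $D^2G_r$ are bounded above by $o(1)$. By (\ref{cut}) and (\ref{expand}),
$$\limsup_{r\to0}Q_r(f_TJ)\le\frac CT-2\eps p^2t_0 .$$
This is negative for $T$ large, which contradicts $z''_r\in\Mc(F_r)$.
\end{proof}

The next lemma says that minimal geodesics cannot separate only in the direction of the flow.

\begin{lemma}\label{sync}
There are uniform constants $c_1,r_0>0$ with the following property. Let $z,z'\in\Mc(F)\cap D$ and let $I\ni0$ be a compact interval with $d_I(z,z')\le r_0$. Then $d^\perp(\varphi_tz,\varphi_tz')\ge c_1d_I(z,z')$ for some $t\in I$.
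\end{lemma}

\begin{proof}
Write $\delta_t=d^\perp(\varphi_tz,\varphi_tz')$. Since $D$ is uniformly transverse to the flow, $d(z,z')\le C\delta_0$.

Let $t\in I$, say $t\ge0$, and let $s$ realize $\delta_t$. If $r_0$ and $s_0$ are small, two lifts $\gamma,\gamma'$ that start close to each other remain close on $I$, and $d(\gamma(t+s),\gamma'(t))\le C\delta_t$. Apply (F3), in both orders, to $\gamma|_{[-1,t+s]}$ and $\gamma'|_{[-1,t]}$. This gives $|s|\le C(\delta_0+\delta_t)$. Hence $d(\varphi_tz,\varphi_tz')\le C(\delta_0+\delta_t)$. The case $t\le0$ is symmetric.
\end{proof}

\subsection{Proof of Proposition \ref{cutting}}

We adapt Kato's argument for continuum-wise expansive homeomorphisms \cite{Ka}.

Start from a smooth metric, take $c_1$ from Lemma \ref{sync}, and let $F_r$ be given by Proposition \ref{walls}, with $r<\min(\rho,r_0/4)$. A Hausdorff limit of continua is a continuum. So, by (F2), there are $T_1>0$ and a $C^2$-neighborhood $\Uc$ of $F_r$ such that, for $F\in\Uc$, no continuum of $\Mc(F)$ satisfies (ii) together with (i) for $|t|\le T_1$.

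Let $F\in\Uc$, and write $d_j=d_{[-jT_1,jT_1]}$. We claim that a continuum $\Gamma\subset\Mc(F)\cap D$ with $d_j$-diameter at least $r$ has $d_{j+1}$-diameter greater than $4r$. If not, Lemma \ref{sync} gives $|t|\le jT_1$ such that $\varphi_t\Gamma$ satisfies (ii). This continuum also satisfies (i) for times in $[-T_1,T_1]$, which is excluded.

Such a $\Gamma$ therefore has two points at $d_{j+1}$-distance greater than $4r$. Consider the connected component of each of them in the closed $d_{j+1}$-ball of $\Gamma$ of radius $r$ around it. By the boundary bumping theorem, each component reaches the boundary of its ball. We obtain two subcontinua of $d_{j+1}$-diameter at least $r$, at $d_{j+1}$-distance at least $2r$ from each other.

By induction, if $\Mc(F)\cap D$ has a connected component of diameter at least $r$, then for every $j$ it contains $2^j$ points that are $r$-separated for $d_j$.

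Now apply Proposition \ref{few} to $F_r$, with $h<(\log2)/(2T_1)$ and $S=2jT_1$ large. We get smooth metrics $F\in\Uc$, arbitrarily close to $F_r$, for which these $2^j$ points cannot exist. All the components of the compact set $\Mc(F)\cap D$ then have diameter less than $r$. Each of them has a relatively open and closed neighborhood of diameter less than $\rho$. A finite cover by such neighborhoods yields the required partition. \qed

\subsection{Proof of Corollary \ref{cor}}

Hyperbolicity follows from Theorem \ref{main}, applied to all integers $R$. It remains to bound the dimension.

Let $\Mc(F_0)$ be hyperbolic. Invariant cone fields persist near $\Mc(F_0)$ under $C^2$-small perturbations of the metric. So there are $r,\lambda,C>0$ such that, for $F$ near $F_0$ and $z,z'\in\Mc(F)\cap D$,
$$d_{[-S/2,S/2]}(z,z')\le r\ \Longrightarrow\ d(z,z')<Ce^{-\lambda S}.$$

Let $q\ge1$ be an integer. Apply Proposition \ref{few} with $h<\lambda/q$ and $S$ large. We find metrics arbitrarily close to $F_0$ for which each $\Mc(F)\cap D$ is covered by finitely many open balls whose radii $\rho_i$ satisfy $\sum\rho_i^{1/q}<1/q$. The same applies near every metric close to $F_0$, and the property is open by (F2).

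Hence, for a generic metric, the sets $\Mc(F)\cap D$ have Hausdorff dimension $0$. Finally, $\Mc(F)$ is a finite union of Lipschitz images of the sets $(\Mc(F)\cap D)\times[0,1]$, so its dimension is at most $1$. \qed

\end{document}
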